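\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcounter{proc}[section]
\renewcommand{\theproc}{\thesection.\arabic{proc}}
\newcommand{\proc}[1]{\refstepcounter{proc}\par\medskip\noindent{\bf\theproc\quad #1}\quad\ignorespaces}

\title{Good local fundamental groups in 4--manifold topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the controlled disk embedding theorem for topological 4--manifolds whose local fundamental groups are good. Nothing is assumed about the global fundamental group, the local groups may vary from point to point, and the estimates do not depend on which good groups occur. This supplies the Whitney trick needed for controlled surgery in dimension four and for the controlled h--cobordism theorem in dimension five, extending the locally simply connected theory of Freedman and Quinn.
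\end{abstract}

Surgery in dimension four and the s--cobordism theorem in dimension five both come down to embedding disks. Whether this can be done depends on the fundamental group, and the groups for which it can are called good. Freedman \cite{F,F1} treated the trivial group and then the poly-(finite or cyclic) groups. Groups of subexponential growth were added by Freedman--Teichner \cite{FT} and Krushkal--Quinn \cite{KQ}, and groups of finite collision rank by Krushkal \cite{K2}. A recent preprint \cite{O} shows that the free group of rank two is not good. Some hypothesis on the fundamental group is therefore needed. We show that it only has to hold locally.

The setting for such a statement is controlled topology. The manifold $M$ comes with a map $p$ to a metric space $X$, and the {\it size\/} of a subset of $M$ is the diameter of its image. One starts with small data and asks for a small solution. In high dimensions the Whitney trick causes no difficulty here, whatever the local fundamental groups \cite{Q1}. In dimension four the general controlled theorems \cite{Q3}, \cite[Sections 5.4, 7.2]{FQ} and the controlled surgery sequence \cite{PQR} assume that these groups are trivial. Yamasaki \cite{Y} raised the problem of allowing good local groups. Hegenbarth and Repov\v s \cite{HR} explain the interest of controlled methods for manifolds whose fundamental group is not good.

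The difficulty can be seen in \cite{KQ}. There an intersection point is pushed along a chain of caps until its group element cancels. The length of the chain is dictated by the double point loops, and is not bounded in terms of the size of the data. For an arbitrary good group the definition gives no estimate at all.

For $K\subset M$ write $M(K,s)$ for the set of points whose image is at distance less than $s$ from $p(K)$. Call $p$ {\it $(r,s)$--good\/} if, for every finite connected complex $K$ mapped into $M$ with size less than $r$, the image of $\pi_1K$ in $\pi_1M(K,s)$ is a good group. A {\it $\delta$--problem\/} consists of the usual data for disk embedding, namely disks $f_i$, algebraically transverse spheres $g_i$, and Whitney disks for the excess intersections, all of size less than $\delta$; see 1.2.

\begin{theorem}
Let $X$ be a compact metric space and $\epsilon>0$. There is $s>0$, and for every $r>0$ there is $\delta>0$, with the following property. Suppose $p\colon M^4\to X$ is $(r,s)$--good and $(f_i,g_i)$ is a $\delta$--problem in $M$. Then the framed boundaries of the $f_i$ bound disjoint locally flat embedded disks of size less than $\epsilon$. These disks have framed transverse spheres of size less than $\epsilon$, homotopic to the $g_i$.
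\end{theorem}

The numbers $s$ and $\delta$ do not depend on $M$, on $p$, or on the groups. If $p$ is a proper simplicial map to a finite complex, and the components of its point inverses have good fundamental groups, then for every $s$ it is $(r,s)$--good for some $r$. The same holds for a fibre bundle over a finite complex whose fibre has good fundamental group. The projection of $\Sigma\times T^2$ to a hyperbolic surface $\Sigma$ is an example where $\pi_1M$ is not good. When $X$ is a point the theorem is the uncontrolled one \cite[Theorem A]{PRT}, so by \cite{O} the hypothesis on $p$ cannot be dropped. A version with explicit estimates, which includes bounded control over noncompact spaces, is given in 4.1.

In Section 5 we deduce that small hyperbolic forms split off as small $S^2\times S^2$ summands, and that small handles of a 5--dimensional h--cobordism which cancel algebraically can be cancelled with control. These are the steps of controlled surgery and of the controlled h--cobordism theorem that use the Whitney trick. We do not rework the controlled algebra which precedes them, and we do not enlarge the class of good groups.

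Here is the plan of the proof. We make no attempt to estimate what the good group hypothesis does to a grope. Instead we arrange that it has no room to do harm. Cut $X$ into small pieces, and color each grope by the piece it lies over. Contracting one color at a time makes different colors disjoint, at a cost which depends only on the number of colors. The gropes now form disjoint small clusters, and any construction carried out inside a cluster is automatically small. This gives caps whose double point loops have small nullhomotopies. The nullhomotopies link the clusters up again, so we separate a second time at a coarser scale. The result is a disjoint family of small towers, and the uncontrolled theory applies to each of them.

The individual moves are those of \cite{FQ}. Using contraction to separate families of surfaces goes back to \cite[Section 2.3]{FQ}, and is developed in \cite{FT} and \cite{K1}. The construction of gropes in Section 2 follows the argument sketched in \cite[Remark 1.4]{PRT}, and the transverse spheres in the conclusion are obtained from Clifford tori as in that paper.

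\section{Definitions}

Manifolds are topological and surfaces are generically immersed. We use transversality and normal bundles \cite[Chapters 8, 9]{FQ} without comment. Until Section 4 the metric space $X$ is arbitrary and no assumption is made on $p$.

\proc{Size}
Families of surfaces are {\it locally finite over $X$}: a bounded subset of $X$ meets the images of only finitely many members. When $X$ is compact this means finite. The size of a family is measured one member at a time, and the size of a homotopy is that of its tracks. We write $O(\delta)$ for a bound which is a universal constant times $\delta$.

By a {\it Whitney disk\/} for two intersection points of opposite sign we mean a nullhomotopy of a Whitney circle. It is not required to be framed or embedded unless we say so. A set of intersection points {\it cancels\/} if it can be divided into pairs which have Whitney disks of size $O(\delta)$. For disks or spheres $A,B$ of size $O(\delta)$ this says that Wall's intersection number, or self-intersection number, vanishes when computed in the open set $M(A,O(\delta))$. In particular cancellation is preserved by finger moves, by regular homotopies of spheres of size $O(\delta)$, and by passing to parallel copies of framed spheres.

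\proc{Problems}
A {\it $\delta$--problem\/} consists of immersed disks $f_i\colon(D^2,S^1)\to(M,\partial M)$ with disjoint embedded boundaries, and framed immersed spheres $g_i$, such that
\begin{enumerate}
\item apart from one point of each $f_i\cap g_i$, the intersections between disks and spheres are paired by Whitney disks;
\item the intersections and self-intersections of the spheres are paired by Whitney disks; and
\item all the disks, spheres and Whitney disks have size less than $\delta$.
\end{enumerate}
There is no condition on intersections among the $f_i$. The boundary of $f_i$ is given the framing which extends over $f_i$.

\proc{Gropes and towers}
We use the terminology of \cite[Section 1]{KQ}. Our gropes are disk-like, capped, framed and properly immersed. Thus the bodies are disjointly embedded, and the only intersections are among caps. All branches have the same height; this can be arranged by adding trivial handles with trivial caps. A grope of height $0$ is a framed immersed disk, regarded as both base and cap. Every loop in the body of a grope is nullhomotopic in the grope.

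Framed spheres $g_i$ are {\it transverse\/} to a family of gropes $G_i$ if $g_i$ meets $\bigcup G_j$ in exactly one point, which lies on the base of $G_i$. They are {\it transverse to the bodies\/} if this is true when intersections with caps are ignored. Transverse spheres for a family of immersed spheres are defined in the same way.

A {\it tower\/} is a family of gropes of height 4 whose caps are pairwise disjoint, together with a framed immersed accessory disk for each self-intersection of a cap. The interiors of the accessory disks miss the gropes, but they may intersect one another arbitrarily. This is a 1--storey capped tower with four surface stages. The one infinite construction that we need is the following; see also \cite[Section 1.2]{PRT}.

\begin{theorem}[{\cite[Proposition 3.8 and Theorem 4.1]{FQ}}]
A regular neighborhood of a finite tower contains disjoint locally flat embedded disks with the same framed boundary as the tower.
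\end{theorem}

\proc{Good groups}
A group $\pi$ is {\it good\/} if, for every grope $H$ of height $3/2$ and every homomorphism $\pi_1H\to\pi$, the 4--dimensional thickening of $H$ contains an immersed disk with the same framed boundary whose double point loops have trivial image in $\pi$ \cite{FT}, \cite[Definition 3.2]{PRT}. The same conclusion then holds for height 2, by contracting one side. Subgroups and quotients of good groups are good \cite[Section 1.1]{PRT}. Hence an $(r,s)$--good map stays so if $r$ is decreased or $s$ is increased.

\proc{Moves}
Let $G$ be a family of gropes with spheres transverse to the bodies, and suppose a surface $Z$ meets $G$. A finger move along an arc to the boundary of a cap or upper stage replaces an intersection point by two points of opposite sign on the stage below. The arcs are chosen to avoid each other, the double points, and the attaching circles of higher stages. Repeating this brings the points to the base. There each is removed by tubing $Z$, along an arc in the base, into a parallel copy of the transverse sphere. We call this {\it tubing $Z$ off $G$}. It preserves framings. If the spheres are transverse to $G$, and not only to the bodies, it makes $Z$ disjoint from $G$.

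Suppose the original point was not on the base. Then the parallel copies come in pairs, which we call {\it partners}. Partners have opposite orientations. The loop which joins them along the tubes is homotopic into the body, so it is nullhomotopic near $G$.

Boundary twisting \cite[Section 1.3]{FQ} corrects the framing of a Whitney disk or an accessory disk. It introduces intersections with the surface on which the twisting is done, and no others.

The symmetric contraction of the top stage of a grope lowers its height by one. Surfaces which meet the grope only in caps can be {\it pushed off\/} the contraction \cite[Section 2.3]{FQ}. This is a regular homotopy, supported near arcs in the caps and top stage, and the only new intersections are among the surfaces being pushed.

Each of these moves can be made at all the relevant points simultaneously. It adds to a surface only material lying close to the objects which that surface meets, or to their transverse spheres. So a bounded number of rounds of moves takes objects of size $O(\delta)$ to objects of size $O(\delta)$. This is the only estimate used in Section 2.

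\proc{Casson's lemma}
We recall the proof of this lemma (compare \cite[Lemma 5.1]{PRT}) in order to see that it is controlled.

\begin{lemma}
Let $A$ and $B$ be families of surfaces of size $O(\delta)$. A set of intersections between $A$ and $B$ which cancels can be removed by finger moves of $A$ through itself and a regular homotopy of $B$. Both have size $O(\delta)$ and take place near the Whitney disks.
\end{lemma}

\begin{proof}
Make the Whitney arcs disjoint and embedded by pushing crossings off their ends, and frame the Whitney disks by boundary twisting. Push $A$ off the interior of each Whitney disk, across the arc which lies on $A$. Now do the Whitney moves on $B$. The interiors of the disks meet only $B$ and each other, so the new intersections are all within $B$.
\end{proof}

\section{Small gropes}

In this section a small problem is converted into small gropes. All the cancellation that we use comes from the data, so no assumption on fundamental groups is needed.

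\proc{Cleaning caps}

\begin{lemma}
Suppose $G$ is a family of gropes of positive height, with spheres transverse to the bodies, all of size $O(\delta)$. Then the caps and spheres can be changed, keeping size $O(\delta)$, so that the spheres are transverse to $G$ and the intersections among caps cancel. The spheres change by homotopies of size $O(\delta)$.
\end{lemma}

\begin{proof}
At each intersection of caps choose one of the two sheets and tube it off $G$. At each intersection of a sphere with a cap, tube the sphere off $G$. Do all this at once, using parallel copies of the original spheres. The new caps miss the bodies and the new spheres are transverse to the bodies. Since the copies are added in pairs of partners, each sphere has changed by a homotopy of size $O(\delta)$.

Consider the intersections among the new caps, and those between new caps and new spheres. Each lies on at least one of the parallel copies, near a point where an original sphere met a cap or a sphere. Order the two sheets at each such original point. Given a new intersection point, take the first of its two sheets which is a parallel copy, and exchange that copy for its partner. This divides the new points into pairs. The points of a pair have opposite signs, and their Whitney circle is homotopic to the loop joining the partners. So these intersections cancel.

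Tube the Whitney disks for the cap--sphere intersections off the bodies. Then apply Lemma 1.6 in the complement of the bodies, with $A$ the caps and $B$ the spheres. The spheres become disjoint from the caps. The caps change only by finger moves, so their intersections still cancel.
\end{proof}

\proc{Building gropes}

\begin{lemma}
Fix $h\geq 0$. Given a $\delta$--problem $(f_i,g_i)$, there are gropes $G_i$ of height $h$ with the same framed boundaries as the $f_i$, and spheres transverse to these gropes. The gropes and spheres have size $O(\delta)$, and the spheres differ from the $g_i$ by homotopies of size $O(\delta)$.
\end{lemma}

The constant depends on $h$, but we use only $h\leq 8$.

\begin{proof}
We use induction on $h$, with the additional assertion that the intersections among caps cancel.

For $h=0$, apply Lemma 1.6 to make the spheres transverse to the disks. Remove each intersection among the disks by tubing one sheet into a parallel copy of the sphere transverse to the other. The new disks have the same framed boundaries. Their intersections with each other, and their excess intersections with the spheres, are all intersections among spheres and parallel copies of spheres. These cancel, because the spheres are framed and satisfy 1.2(2). A second application of Lemma 1.6 makes the spheres transverse again.

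Suppose the statement holds for $h$. Choose framed Whitney disks of size $O(\delta)$ for the intersections among caps, with disjoint embedded arcs. For each pair of points, tube one sheet along the Whitney arc in the other sheet. This turns the caps into disjoint embedded framed surfaces, which form stage $h+1$. Each new handle has two framed caps: the Whitney disk, and a normal disk to the sheet along which the tube runs. These may meet the bodies. The spheres were transverse to the old gropes, so they are transverse to the new bodies, and we can tube the new caps off the bodies. We now have gropes of height $h+1$, and Lemma 2.1 completes the induction.
\end{proof}

\proc{Clifford spheres}
Accessory disks and Whitney disks are themselves the disks of a small problem.

\begin{lemma}
Let $S$ be a family of gropes, or of immersed spheres, which has transverse spheres. Let $a_k$ be framed immersed disks with disjoint boundaries on $S$ and interiors disjoint from $S$. Suppose $a_k$ has a corner at a double point $x_k$ of $S$, and that everything has size $O(\delta)$. Let $M'$ be the complement of a thin open regular neighborhood of $S$. Then the $a_k\cap M'$ are the disks of an $O(\delta)$--problem in $M'$. The spheres of this problem have nullhomotopies of size $O(\delta)$ in $M$.
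\end{lemma}

\begin{proof}
Let $T_k\subset M'$ be the Clifford torus at $x_k$. These tori are disjoint and embedded. The torus $T_k$ meets $a_k$ once and misses the other disks. Its two standard circles $\alpha_k,\beta_k$ are meridians of $S$. Tube the meridian disks off $S$ to get framed caps for $\alpha_k$ and $\beta_k$ in $M'$, of size $O(\delta)$. Let $u_k$ be the framed sphere obtained by surgering $T_k$ along $\alpha_k$, using two parallel copies of its cap.

Apart from the points $T_k\cap a_k$, every intersection of a sphere $u_k$ with a disk or a sphere lies on one of these doubled caps. Pair the points by exchanging the two copies, as in 2.1. The points of a pair have opposite signs. Their Whitney circle is homotopic to the corresponding $\beta_k$, and this bounds a cap in $M'$. So the intersections cancel in $M'$.

In $M$, the cap for $\alpha_k$ differs from the meridian disk by a homotopy and the addition of spheres. Each added sphere enters $u_k$ twice with opposite signs, and the two copies are joined by the nullhomotopic loop $\beta_k$. Thus $u_k$ is homotopic to the sphere made from the meridian disk itself, which lies in a small ball about $x_k$. All these homotopies have size $O(\delta)$.
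\end{proof}

\section{Separation by colors}

\proc{Partitions}
An {\it $(n,\lambda,D)$--partition\/} of $X$ is a partition into pieces of diameter at most $D$, each given one of $n$ colors, so that distinct pieces of the same color are at distance at least $\lambda$. A compact space has an $(n,\infty,D)$--partition for every $D>0$ and some $n$: take a finite partition and give each piece its own color.

\proc{Separation}
The point of the next lemma is that its estimate involves only the number of colors. The number of gropes and the number of intersections play no part.

\begin{lemma}
Suppose we have a family of gropes of height $h\geq1$ and size less than $\sigma$, each given one of $n$ colors. Then any neighborhood of their union contains gropes of height $h-1$ and size less than $3^n\sigma$, with the same framed boundaries, such that gropes of different colors are disjoint.
\end{lemma}

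\begin{proof}
There are $n$ steps. In step $k$, contract the top stages of all the gropes of color $k$, and push the caps of colors greater than $k$ off the contractions. We claim that after step $k$ each color up to $k$ is disjoint from every other color, and that all sizes are less than $3^k\sigma$.

Before step $k$ the gropes of color $k$ miss the earlier colors, and they meet the later colors only in caps. The step takes place in a thin neighborhood of color $k$, so it does not disturb the earlier colors. It makes color $k$ disjoint from the later colors, and it creates intersections only among the later colors. Those gropes still have height $h$ and are still properly immersed.

A contracted grope lies in a thin neighborhood of the original one. A grope which is pushed off lies in a thin neighborhood of its union with the finitely many gropes of color $k$ that it met. All of these had size less than $3^{k-1}\sigma$, so the union has size less than $3^k\sigma$.
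\end{proof}

\section{Proof of the theorem}

\proc{The estimates}
We prove the following more precise statement, in which $X$ is any metric space.

\begin{proposition}
There is a universal constant $c$ with the following property. Suppose $X$ has an $(n,\lambda,D)$--partition and an $(n',\lambda',D')$--partition, and that
$$\lambda\geq c\,3^n\delta,\qquad s\geq r\geq D+c\,3^n\delta,\qquad \lambda'\geq c\,3^{n'}s.$$
If $p\colon M\to X$ is $(r,s)$--good, then the conclusion of the theorem holds for every $\delta$--problem in $M$, with $\epsilon=D'+c\,3^{n'}s$.
\end{proposition}

To deduce the theorem, choose an $(n',\infty,\epsilon/2)$--partition of the compact space $X$ and put $s=\epsilon/(2c\,3^{n'})$. Given $r$, we may decrease it so that $r\leq s$. Choose an $(n,\infty,r/2)$--partition and put $\delta=r/(2c\,3^n)$.

The proposition also gives a bounded theorem. Suppose $X$ has finite asymptotic dimension, so that there is an $n$ for which partitions with $n$ colors exist for every $\lambda$. Suppose also that for every $r$ the map $p$ is $(r,s)$--good for some $s$. Then every problem of bounded size has a solution of bounded size.

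We now prove the proposition. At several points $c$ is required to exceed a universal constant.

\proc{The first separation}
By Lemma 2.2 the problem gives gropes $G_i$ of height 8 with transverse spheres $g_i$, all of size $O(\delta)$. Set aside the bottom four stages, and consider the subgropes of height 4 attached to them. In this step and the next we work in a thin neighborhood of these subgropes. The bottom stages are therefore unchanged and the $g_i$ remain transverse.

Choose a point on the attaching circle of each subgrope. Assign the subgrope to the piece of the first partition which contains the image of this point, and give it the color of that piece. Apply Lemma 3.2. The subgropes now have height 3 and size $3^nO(\delta)$, and different colors are disjoint.

Call the union of the subgropes assigned to one piece a {\it cluster}. A cluster is a finite union, and its image lies within $3^nO(\delta)$ of its piece. Since $\lambda\geq c\,3^n\delta$, clusters of the same color are disjoint. So all clusters are pairwise disjoint. Each has size less than $D+c\,3^n\delta\leq r$. Choose pairwise disjoint neighborhoods of the clusters which also have size less than $r$.

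\proc{Inside a cluster}
Apply Lemma 3.2 to one cluster, giving each of its subgropes a different color. The estimate in the lemma is now useless, since the number of colors is not bounded. We use instead the fact that the output lies in the chosen neighborhood. Doing this in every cluster gives pairwise disjoint subgropes of height 2, each of size less than $r$.

Let $H$ be a thin regular neighborhood of one of them. The image of $\pi_1H$ in $\pi_1M(H,s)$ is good. By 1.4 there is an immersed disk in $H$, with the framed boundary of the subgrope, whose double point loops are nullhomotopic in $M(H,s)$. This is the only use of the hypothesis on $p$. We know nothing about the disk except that it lies in $H$, and this is enough to give it size less than $r$.

Use these disks as caps for the bottom four stages. We obtain gropes of height 4, again denoted $G_i$, such that
\begin{enumerate}
\item the $G_i$ have size $O(s)$ and the $g_i$ are transverse to them;
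\item the caps are pairwise disjoint; and
\item the double point loops of the caps have nullhomotopies of size $O(s)$.
\end{enumerate}
In particular the $G_i$ are pairwise disjoint.

\proc{The second separation}
Use the nullhomotopies to get an accessory disk for each double point. Frame these disks by boundary twisting, and tube them off the $G_i$. This gives a tower in which each disk has size $O(s)$. However the accessory disks may intersect one another in long chains. If we applied the theorem of 1.3 now, we would know only that the embedded disks lie near the whole tower.

Let $M'$ be the complement of a thin open regular neighborhood of $\bigcup G_i$. By Lemma 2.3, with $s$ in place of $\delta$, the accessory disks are the disks of an $O(s)$--problem in $M'$. By Lemma 2.2 they can be replaced by gropes $A_k\subset M'$ of height 1, with the same framed boundaries and with transverse spheres $u_k\subset M'$. All of these have size $O(s)$, and the $u_k$ are nullhomotopic in $M$.

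Tube the spheres $g_i$ off the $A_k$, using the $u_k$. Since the $u_k$ lie in $M'$, the $g_i$ are still transverse to the $G_i$. They now miss the $A_k$, they have size $O(s)$, and their homotopy classes are unchanged.

Choose a point on the boundary of each $G_i$. Assign $G_i$, and all the $A_k$ attached to it, to the piece of the second partition which contains the image of this point. Color the $A_k$ accordingly, and apply Lemma 3.2 in a neighborhood of their union which misses the $g_i$. The $A_k$ become framed immersed disks of size $3^{n'}O(s)$, and disks of different colors are disjoint. Take these as the new accessory disks.

For each piece $Y$ of the second partition, the gropes and disks assigned to $Y$ form a finite tower $T_Y$. Its image lies within $3^{n'}O(s)$ of $Y$. Towers of different colors are disjoint by construction. Towers of the same color are disjoint because $\lambda'\geq c\,3^{n'}s$. Each $T_Y$ has size less than $D'+c\,3^{n'}s=\epsilon$.

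\proc{The disks}
The sphere $g_i$ meets the union of the towers in a single point, on the base of $G_i$. Choose an annular collar of the boundary of this base which contains the point and misses the attaching circles. Deleting the collars leaves towers which miss all the spheres. Give these pairwise disjoint regular neighborhoods, of size less than $\epsilon$ and disjoint from the spheres, and apply the theorem of 1.3 in each.

Putting the collars back gives disjoint locally flat disks with the framed boundaries of the $f_i$. The neighborhoods can be taken so thin that these disks have size less than $\epsilon$. The $g_i$ are transverse to the disks, and have size $O(s)<\epsilon$. This proves the proposition and the theorem. \qed

\section{Surgery and h--cobordisms}

The three statements of this section have the same quantifiers as the theorem. The compact space $X$ and $\epsilon>0$ are given. There is then an $s>0$, and for each $r>0$ a $\delta>0$, for which the statement holds.

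\proc{The Whitney trick}

\begin{lemma}
Suppose $p\colon M\to X$ is $(r,s)$--good and $S$ is a family of immersed spheres which has transverse spheres. Suppose some of the double points of $S$ are paired by Whitney disks, and that all the spheres and disks have size less than $\delta$. Then these pairs have disjoint framed embedded Whitney disks of size less than $\epsilon$, with interiors disjoint from $S$.
\end{lemma}

\begin{proof}
Make the Whitney arcs disjoint and embedded, frame the disks by boundary twisting, and tube them off $S$. By Lemma 2.3 they become the disks of an $O(\delta)$--problem in the complement $M'$ of a thin neighborhood of $S$.

Let $K$ be a finite connected complex in $M'$ of size less than $r$. A nullhomotopy in $M(K,s)$ of a loop in $K$ can be tubed off $S$. This moves it a distance $O(\delta)$, so for small $\delta$ the result lies in $M'(K,2s)$. The image of $\pi_1K$ in $\pi_1M'(K,2s)$ is therefore a quotient of its image in $\pi_1M(K,s)$, and is good. Thus $M'$ is $(r,2s)$--good. Take $s$ to be half the number given by the theorem, and apply the theorem in $M'$.
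\end{proof}

\proc{Hyperbolic forms}

\begin{corollary}
Suppose $p\colon M\to X$ is $(r,s)$--good and $a_i,b_i$ are framed immersed spheres in $M$. Suppose all their intersections and self-intersections, except one point of each $a_i\cap b_i$, are paired by Whitney disks, and that the spheres and disks have size less than $\delta$. Then the spheres are regularly homotopic to disjoint pairs $a_i\cup b_i$ of embedded spheres meeting in one point, each pair of size less than $\epsilon$. In particular $M$ has a corresponding family of $S^2\times S^2$ summands of size less than $\epsilon$.
\end{corollary}

\begin{proof}
Let $S$ be the family of all the spheres. Take a parallel copy of $b_i$ as a dual for $a_i$, and a parallel copy of $a_i$ as a dual for $b_i$. The excess intersections between $S$ and these copies cancel. By Lemma 1.6, after finger moves on $S$, the copies become transverse spheres for $S$. The double points of $S$ other than the distinguished ones still cancel. Apply Lemma 5.1 with $\epsilon/10$ in place of $\epsilon$, and do the Whitney moves. A regular neighborhood of each resulting pair is a punctured $S^2\times S^2$.
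\end{proof}

\proc{Thin h--cobordisms}
Let $W$ be a compact 5--dimensional cobordism from $M_0$ to $M_1$, a product along its sides, with a map to $X$. It is a {\it $(\delta,h)$--cobordism\/} if it deformation retracts to each end by a homotopy of size less than $\delta$. A handle decomposition of $W$ on $M_0$ is {\it $\delta$--trivial\/} if
\begin{enumerate}
\item the handles have index 2 or 3, and the handles and the arcs of the collars have size less than $\delta$; and
\item in the middle level $N$, the belt spheres $A_i$ of the 2--handles and the attaching spheres $B_i$ of the 3--handles are indexed by the same set, and their intersections, except one point of each $A_i\cap B_i$, are paired by Whitney disks of size less than $\delta$.
\end{enumerate}
This is the geometric form of the vanishing of controlled torsion, and we take it as the hypothesis. The definition of an $(r,s)$--good map applies to $W$ without change.

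\begin{corollary}
Suppose $W\to X$ is $(r,s)$--good and $W$ is a $(\delta,h)$--cobordism with a $\delta$--trivial handle decomposition. Then $W$ has a product structure $M_0\times I$, extending the one on its sides, whose arcs have size less than $\epsilon$.
\end{corollary}

\begin{proof}
The manifold $W$ is obtained from $N$ by adding small collars and small 3--handles on both sides. By general position a nullhomotopy in $W$ of a loop in $N$ can be moved into $N$ through a distance $O(\delta)$. As in 5.1 it follows that $N$ is $(r,2s)$--good.

We next find transverse spheres for $A\cup B$. The attaching circle of each 2--handle has a nullhomotopy of size $O(\delta)$ in $M_0$, which we may take to miss all the attaching regions. Together with a parallel copy of the core, it gives a sphere in $N$ which meets $A$ in one point of $A_i$. These spheres need not be framed, but they can be used to make Whitney disks miss $A$.

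Let $\hat A_i$ be a parallel copy of $B_i$. Its excess intersections with $A$ cancel. Make the Whitney disks miss $A$, frame them by twisting along $\hat A$, and do the Whitney moves on $\hat A$. Now the $\hat A_i$ are framed transverse spheres for $A$. They are regularly homotopic to parallel copies of the $B_i$, so their intersections with $B$ cancel. Turning $W$ over gives framed transverse spheres $\hat B_i$ for $B$, whose intersections with $A$ cancel.

Choose Whitney disks for $\hat A\cap B$. Tube them off $B$ using $\hat B$, and frame them by twisting along $\hat A$. Push $A$ off their interiors across the arcs which lie on $B$. This is an isotopy of $A$. It adds cancelling pairs to $A\cap B$, and it can be chosen to miss $\hat A$ and $\hat B$. The Whitney moves on $\hat A$ now make $\hat A$ disjoint from $B$ and leave it transverse to $A$. Repeat this with the roles of $A$ and $B$ exchanged. After these isotopies, which have size $O(\delta)$, the spheres $\hat A\cup\hat B$ are transverse to $A\cup B$.

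Apply Lemma 5.1 in $N$, with a number $\epsilon'\geq\delta$ in place of $\epsilon$. The Whitney disks it provides are disjoint, so the Whitney moves form an ambient isotopy of size less than $\epsilon'$. An isotopy of $A$ can be replaced by the inverse ambient isotopy applied to $B$. Altogether, an isotopy of the attaching maps of the 3--handles of size $O(\epsilon')$ makes $B_i$ meet $A$ in a single point of $A_i$. The handles then cancel in disjoint pairs of size $O(\epsilon')$. Absorbing these pairs into the collar gives a product structure whose arcs have size $O(\epsilon')$. It remains to take $\epsilon'$ to be a sufficiently small universal multiple of $\epsilon$.
\end{proof}

\end{document}
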